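\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb,hyperref}
\newcommand{\M}{\mathcal{M}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\A}{\mathcal{A}}
\renewcommand{\AA}{\mathbb{A}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Res}{\operatorname*{Res}}
\newcommand{\sint}{\int^{\mathrm{sp}}}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title[Volumes of open strings and open intersection numbers]{Weil--Petersson volumes of moduli spaces of open strings compute open intersection numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
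We prove, in every genus, an open string version of Mirzakhani's theorem relating Weil--Petersson volumes to intersection numbers. From the moduli space of crowned hyperbolic surfaces we remove the surfaces carrying an orthogeodesic arc shorter than $\varepsilon$. For long cuffs, the remaining volume is given to leading order by a homogeneous polynomial. Its even coefficients are the open intersection numbers of Pandharipande, Solomon and Tessler, and its other coefficients are Buryak's boundary descendants. As $\varepsilon\to0$, the volume is a polynomial in $\log\varepsilon$ up to a vanishing error, and we express this entire polynomial through open intersection numbers. The proof cuts crowned surfaces into flippered surfaces and continues the coupling constant of Chekhov's action to zero.
\end{abstract}
\maketitle

\section{Introduction}

Worldsheets of closed strings uniformize to hyperbolic surfaces, and the volumes of their moduli spaces encode intersection theory. Mirzakhani \cite{Mir} showed that the Weil--Petersson volume of the moduli space of genus $h$ surfaces with cuffs of lengths $b_1,\dots,b_m$ is a polynomial of the form
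\begin{equation}\label{eq:mirz}
V_{h,m}(\vec b)=\sum_{a_1+\dots+a_m=3h-3+m}\langle\tau_{a_1}\cdots\tau_{a_m}\rangle_h\prod_{i=1}^m\frac{b_i^{2a_i}}{(2a_i)!!}+\text{terms of lower degree}.
\end{equation}
Worldsheets of open strings are bordered Riemann surfaces with interior and boundary marked points. Their intersection theory was initiated by Pandharipande, Solomon and Tessler \cite{PST}, and the open analogue of Witten's conjecture was proved by Buryak and Tessler \cite{BT}. These worldsheets uniformize to crowned hyperbolic surfaces. As Huang and Telpukhovskiy point out in \cite{HT25}, the obstacle to an open version of Mirzakhani's theory is that the Weil--Petersson volumes are now usually infinite.

One can obtain finite volumes by damping the volume form, either with Chekhov's action \cite{Che,HT25,HT26} or with the potential of Goncharov and Sun \cite{GS24,GS26}. Outside a few simple topologies, the neck recursions of these papers express the result as an integral of a \emph{closed} volume polynomial against functions independent of $\vec b$. Its degree in $\vec b$ is therefore smaller than the dimension of the moduli space. To our knowledge, no relation between these volumes and open intersection numbers was known.

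In this paper we prove the open version of \eqref{eq:mirz} for the undamped volume form, restricted to a thick part of moduli space. We also determine all lower order terms of the renormalized volume. The flippered surfaces of \cite{HT26} are the main geometric tool.

The closest earlier result is due to Safnuk \cite{Saf}. He considers surfaces without boundary marked points, integrates Kontsevich's piecewise linear form over ribbon graphs with boundary, and obtains the Kontsevich--Penner model. Alexandrov \cite{Ale} had identified this model with the extended open partition function. Thus, in the absence of boundary marked points, the leading polynomial in Theorem~\ref{thm:main} was known as a combinatorial volume. Our cutoff is modelled on that of Gendulphe \cite{Gen} and Stanford \cite{Sta} for one-sided geodesics, and a similar condition on arcs appears in Cho's open-closed string vertices \cite{Cho}.

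\subsection{Moduli spaces of open strings and their thick parts}

We use the following notation.
\begin{itemize}
\item $\Sigma$ is a connected oriented surface of genus $h$ with $m$ labelled boundary circles, called \emph{cuffs}, and $l\geqslant1$ further boundary circles, which form the \emph{free boundary}. The free boundary has $n$ labelled punctures. A free boundary circle without punctures is a \emph{mirror}.
\item The \emph{doubled genus} is $g=2h+l-1$, so $\chi(\Sigma)=1-g-m$. We always assume $2g-2+n+2m>0$.
\item For $\vec b\in(0,\infty)^m$, the space $\M_\Sigma(\vec b)$ parametrises hyperbolic metrics on $\Sigma$ with geodesic boundary, cuffs of lengths $\vec b$, and a \emph{tine} (half-cusp) at each puncture. The lengths of mirrors are not fixed. We write $|\vec b|=\sum b_i$.
\item $\M_{g,n,m}(\vec b)$ is the disjoint union of the $\M_\Sigma(\vec b)$ over all topological types with the given $(g,n,m)$. It is the hyperbolic model of the moduli space of \cite{PST}, and has dimension
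\[D=3g-3+n+2m.\]
\item $\Omega$ is the Weil--Petersson volume form (Definition~\ref{def:form}). All integrals are orbifold integrals, so that $V_{1,1}(b)=(b^2+4\pi^2)/48$.
\end{itemize}

\begin{definition}[thick volume]
An \emph{arc} on $X\in\M_\Sigma(\vec b)$ is a geodesic segment meeting the free boundary orthogonally at both ends. For $0<\varepsilon\leqslant\frac12$, let $\Vol^\varepsilon_{g,n,m}(\vec b)$ be the volume of the set of $X\in\M_{g,n,m}(\vec b)$ with no arc shorter than $\varepsilon$. Define $\Vol^\varepsilon_\Sigma(\vec b)$ likewise. Throughout,
\[L=-\log\sinh^2(\varepsilon/2)>2.\]
\end{definition}

Let $F^c(t)$ be the generating series of the closed intersection numbers in the variables $t=(t_0,t_1,\dots)$, with genus $h$ weighted by $u^{2h-2}$. The open intersection numbers are the coefficients of
\[
F^o(t,s_0)=\sum\frac{u^{g-1}}{n!\,m!}\langle\tau_{a_1}\cdots\tau_{a_m}\sigma^n\rangle^o_g\;t_{a_1}\cdots t_{a_m}s_0^n .
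\]
They vanish unless $2\sum a_i=D$. They are relative Euler numbers, normalized by $2^{-(g+n-1)/2}$, constructed in \cite{PST} for $g=0$ and by Solomon and Tessler for $g>0$ (see \cite{Tes}). By \cite{BT}, $F^o$ is the solution of the open KdV equations studied in \cite{Bur}, and this is the only description that we use. Buryak's extended potential \cite{Bur} is given by
\begin{equation}\label{eq:ext}
\exp F^{o,\mathrm{ext}}=\exp\Bigl(\sum_{k\geqslant1}\frac{u^ks_k}{(k+1)!}\,\partial_{s_0}^{k+1}\Bigr)\exp F^o .
\end{equation}
Following him, we put $t_{k+1/2}=s_k$. The coefficients of $F^{o,\mathrm{ext}}$ then define brackets containing the \emph{boundary descendants} $\tau_{k+1/2}$, with $\tau_{1/2}=\sigma$.

\subsection{Main results}

The letter $K$ denotes constants depending only on $(g,n,m)$.

\begin{theorem}[open Mirzakhani theorem, \S\ref{sec:leading}]\label{thm:main}
For all $(g,n,m)$, all $\vec b\in(0,\infty)^m$ and all $\varepsilon\in(0,\frac12]$,
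\[
\Biggl|\Vol^\varepsilon_{g,n,m}(\vec b)-\sum_{\alpha_1+\dots+\alpha_m=D}\langle\tau_{\alpha_1/2}\cdots\tau_{\alpha_m/2}\,\sigma^n\rangle^o_g\prod_{i=1}^m\frac{b_i^{\alpha_i}}{\alpha_i!!}\Biggr|\leqslant K\,L\,(L+|\vec b|)^{D-1},
\]
where the $\alpha_i$ are non-negative integers.
\end{theorem}

For any fixed $\varepsilon$, the thick volumes therefore determine all open intersection numbers, with exactly the normalization of \eqref{eq:mirz}. In particular, their leading coefficients satisfy the open KdV equations. Odd powers of the cuff lengths, which are absent in the closed theory, account for the boundary descendants.

\begin{theorem}[renormalized volume, Theorem~\ref{thm:finite}]\label{thm:fp}
There is a unique polynomial $P_{g,n,m}(\vec b;L)$ in $L$ such that
\[
\bigl|\Vol^\varepsilon_{g,n,m}(\vec b)-P_{g,n,m}(\vec b;L)\bigr|\leqslant K\varepsilon\,(L+|\vec b|)^{D-1}.
\]
\end{theorem}

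We call $V^{\mathrm{ren}}_{g,n,m}(\vec b)=P_{g,n,m}(\vec b;0)$ the \emph{renormalized volume}. To state its value, we first recall the full form of \eqref{eq:mirz}. For a measure or density $\nu$ on $(0,\infty)$, put $t_a(\nu)=\int b^{2a}\,\dd\nu(b)/(2a)!!$. Put $\gamma_0=\gamma_1=0$ and $\gamma_a=-(-2\pi^2)^{a-1}/(a-1)!$ for $a\geqslant2$. Then, by \cite{Mir} and the formula for $\kappa$-classes in \cite{MZ},
\begin{equation}\label{eq:closed}
\sum_{2h-2+m>0}\frac{u^{2h-2+m}}{m!}\int V_{h,m}\,\dd\nu^{\otimes m}=F^c\bigl(\gamma+u\,t(\nu)\bigr).
\end{equation}
Fix a finite sum $\mu=\sum_i\lambda_i\delta_{b_i}$ with formal coefficients $\lambda_i$, and set
\begin{equation}\label{eq:gen}
t^*=\gamma+u\,t(\mu),\qquad
\F(s;L)=\sum_{g,n,m}\frac{u^{g-1+m}s^n}{n!\,m!}\int P_{g,n,m}(\,\cdot\,;L)\,\dd\mu^{\otimes m}.
\end{equation}
Write $\int_\Gamma$ for $\frac1{2\pi i}\int_{1/2-i\infty}^{1/2+i\infty}$, and let
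\[
p(v)=\frac{v\sin\pi v}{2\pi},\qquad Y(w)=\int_0^w\frac{v\sin2\pi v}{2\pi}\,\dd v .
\]
For small $w$, define
\begin{equation}\label{eq:rhoH}
\begin{gathered}
\rho(d)=d\int_\Gamma e^{-vd}\sum_{k\geqslant1}\frac{p(w)^k}{k\,p(v)^k}\,\dd v,\qquad
H=-\int_\Gamma Y'(v)\sum_{k\geqslant3}\frac{p(w)^k}{k\,p(v)^k}\,\dd v,\\
\vartheta(b)=\frac{\cosh(wb)-1+\rho(b)}{b},\qquad
E=\log\frac{p'(w)}{w}+\int_0^\infty\Bigl(\cosh(wd)+\frac{\rho(d)}2\Bigr)\frac{\rho(d)}{d}\,\dd d .
\end{gathered}
\end{equation}
These are convergent power series in $x=w^2/2$ without constant term, and so is $p(w)$. Finally, put
\begin{equation}\label{eq:Q}
Q=\frac{s\,(p(w)-x)+H}{u}+E+\sum_i\lambda_i\vartheta(b_i)+u\sum_{a\geqslant0}t_a(\rho)\,\partial_{t_a}.
\end{equation}

\begin{theorem}[exact formula, \S\ref{sec:exact}]\label{thm:exact}
Substitute $x=u\,\partial_{s_0}$ in $Q$. Then
\[
\exp\bigl(\F(s;0)+F^c(t^*)\bigr)=e^{Q}\exp\bigl(F^o(t,s_0)+F^c(t)\bigr)\Big|_{t=t^*,\ s_0=s}.
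\]
Moreover, $\exp\F(s;L)=e^{uL\,\partial_s^2}\exp\F(s;0)$.
\end{theorem}

Without $e^Q$, the first identity would be the literal open analogue of \eqref{eq:closed}. All corrections to that analogue, in all genera, come from the single operator $Q$.

\begin{corollary}[\S\ref{sec:leading}]\label{cor:polylog}
$P_{g,n,m}(\vec b;L)$ is a real polynomial in $L$, the $b_i$ and the polylogarithms $\mathrm{Li}_j(\pm e^{-b_i})$, $j\geqslant1$.
\end{corollary}

\begin{remark}
We prove that the volumes solve the open KdV equations to leading order. Their identification with Euler numbers then rests on \cite{BT}, and we do not give a new proof of that theorem.
\end{remark}

Table~\ref{table} lists the first renormalized volumes (see \S\ref{sec:examples}).

\begin{table}[ht]
\begin{tabular}{|c|c||c|c|}\hline
$(g,n,m)$&$V^{\mathrm{ren}}_{g,n,m}$&$(g,n,m)$&$V^{\mathrm{ren}}_{g,n,m}$\\\hline
$(0,3,0)$&$1$&$(0,2,1)$&$2\log(2\cosh\frac b2)$\\\hline
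$(0,4,0)$&$0$&$(0,3,1)$&$b^2+2\pi^2$\\\hline
$(0,5,0)$&$6\pi^2$&$(0,0,2)$&$2\log(4\cosh\frac{b_1}2\cosh\frac{b_2}2)$\\\hline
$(0,6,0)$&$360\,\zeta(3)$&$(1,0,1)$&$\frac14(b^2+2\pi^2)$\\\hline
\end{tabular}
\medskip
\caption{Some renormalized volumes.}\label{table}
\end{table}

\subsection*{Organisation of the paper}
Section~\ref{sec:cuts} extends the Nielsen cut formulae of \cite{HT26} to surfaces with mirrors. Section~\ref{sec:coupling} computes flippered volumes for an arbitrary coupling constant and continues them to a punctured disk about zero. Section~\ref{sec:thick} recovers the thick volume from them by inclusion--exclusion. Section~\ref{sec:open} identifies the result with a Fourier transform of the KdV wave function and proves the main theorems. Section~\ref{sec:examples} contains examples.

\section{Flippered surfaces with mirrors and their Nielsen cuts}\label{sec:cuts}

\subsection{Volume form and action}

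As in \cite{HT26}, we now allow the $j$-th puncture of $\Sigma$ to be a \emph{flipper}. This is a half-funnel bounded by an orthogeodesic \emph{strap} of length $c_j$, and $c_j=0$ denotes a tine. Straps do not count as arcs. The bi-infinite boundary geodesics are called \emph{arches}. We record lengths of straps and arcs by
\[q_j=\sinh^2(c_j/2),\qquad q_\eta=\sinh^2(\ell_\eta/2),\]
and write $\M_\Sigma(\vec b;\vec q)$ for the moduli space with fixed cuffs and straps. The disk with $n$ punctures is $\DD_n$. The \emph{crown} $\AA_n$ is the annulus with one cuff and $n$ punctures.

Let $\A$ be a set of disjoint simple arcs on $X$. The \emph{Nielsen cut} $X\|\A$ is obtained by cutting along $\A$ and attaching a flipper to each side of each cut.

\begin{definition}[volume form]\label{def:form}
Regard the mirrors as cuffs of lengths $d_1,\dots,d_k$, and let $\Omega^{\mathrm{WP}}$ be the form of \cite[Definition~4.6]{HT26}. Without flippers, it is the product of the differentials of the shearing coordinates, divided by the differentials of the cuff lengths. We put
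\[\Omega=\Omega_\Sigma=2^{-\chi(\Sigma)}\,\Omega^{\mathrm{WP}}\wedge\dd d_1\wedge\dots\wedge\dd d_k,\]
and treat $\Omega$ as a positive measure.
\end{definition}

On a pair of pants, the map from shears to boundary lengths has determinant $\pm2$. The factor $2^{-\chi}$ thus gives a pair of pants with fixed boundary lengths volume $1$. By (F1) below, it yields Mirzakhani's normalization $\bigwedge\dd\ell\wedge\dd\tau$ on surfaces with only cuffs.

\begin{definition}[renormalized boundary length]
Remove from $X$ its flippers, and at each tine the region cut off by the horocyclic segment of length $1$. Let $\Lambda(X)$ be the length of the remaining part of the free boundary, plus $\sum_{c_j>0}\log q_j$.
\end{definition}

If there are no mirrors, then $\Lambda$ is twice the generalized Chekhov action of \cite[Definition~3.8]{HT26}. Indeed, the essential intervals used there end at the unit horocycles and at distance $\log\coth(c_j/2)$ from the straps. Both $\Omega$ and $e^{\Lambda}$ extend multiplicatively to disconnected surfaces. We quote four facts from \cite{HT26}, in our normalization.

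\begin{itemize}
\item[(F1)] (Theorem~4.12.) For an interior simple closed geodesic $\delta$, we have $\Omega_\Sigma=\Omega_{\Sigma\setminus\delta}\,\dd\ell_\delta\,\dd\tau_\delta$.
\item[(F2)] (Theorem~4.13.) For a simple arc $\eta$ with both ends on arches, we have $\Omega_\Sigma=2\,\Omega_{\Sigma\setminus\eta}\,\dd\log q_\eta$. The factor $2$ comes from $\chi(\Sigma\setminus\eta)=\chi(\Sigma)+1$.
\item[(F3)] (Propositions~4.20, 4.22, B.1, B.3.) For $\AA_1$ with cuff length $d$, put $C=\cosh(d/2)$ and $R=\sqrt{C^2+q}$. Then
\[\Omega=\frac{R+C}{2R},\qquad e^{\Lambda/2}=R+C.\]
For $\DD_3$, put $\Delta=\sum\cosh^2c_j+2\prod\cosh c_j-1$ and $M=\sum\cosh c_j-1+\sqrt\Delta$. Then $\Omega=M/(4\sqrt\Delta)$ and $e^{\Lambda/2}=M/4$.
\item[(F4)] (Proof of Theorem~5.9.) The space $\M_{\AA_n}(d;\vec q)$ is parametrised by the $(d_1,\dots,d_n)\in\RR^n$ with sum $d$, in such a way that
\[\Omega=\prod_j\Omega_{\AA_1}(|d_j|;q_j)\,\dd d_1\cdots\dd d_{n-1},\qquad\Lambda=\sum_j\Lambda_{\AA_1}(|d_j|;q_j).\]
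\end{itemize}

\subsection{Cutting along arcs which end on mirrors}

Formula (F2) needs a correction when the arc meets a mirror.

\begin{proposition}[Nielsen cuts]\label{prop:cut}
Let $\A$ be a set of $k$ disjoint simple arcs. Then
\[
\Lambda(X)=\Lambda(X\|\A)-2\sum_{\eta\in\A}\log q_\eta,\qquad
\frac{\Omega_\Sigma}{\prod(1-e^{-d})}=2^k\,\Omega_{\Sigma\setminus\A}\prod_{\eta\in\A}\dd\log q_\eta,
\]
where the product in the denominator runs over the lengths $d$ of the mirrors met by $\A$.
\end{proposition}

\begin{proof}
The first identity is immediate from the definition of $\Lambda$. For the second, it suffices by induction to treat a single arc $\eta$. If $\eta$ meets no mirror, this is (F2).

\smallskip\noindent\textsc{Both ends on one mirror.}
The arc and the mirror fill a pair of pants. Applying (F1) to $X$ and to $X\|\eta$, we may assume that $X$ is this pair of pants. Then $X\|\eta$ consists of two copies of $\AA_1$, with quantities $C_i,R_i$ as in (F3). The arc divides the mirror into segments of lengths $e_1,e_2$, and the pentagon formula \cite[Theorem~2.3.4]{Bus} gives $\sinh(e_i/2)=C_i/\sqrt{q_\eta}$. Put $T_i=\tanh(e_i/2)=C_i/R_i$. Since $d=e_1+e_2$,
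\[
|\dd d|=(T_1+T_2)\,|\dd\log q_\eta|,\qquad 1-e^{-d}=\frac{2(T_1+T_2)}{(1+T_1)(1+T_2)}.
\]
The quotient is $2\cdot\frac{1+T_1}2\cdot\frac{1+T_2}2\,|\dd\log q_\eta|$, as required.

\smallskip\noindent\textsc{The annulus with one mirror and one puncture.}
Let $\eta$ join the arch to the mirror and have length $\ell$. Then $X\|\eta$ is a triangle with straps $(c,\ell,\ell)$. Put $S=\sinh(d/2)$ and $C=\cosh(d/2)$. The pentagon formula gives $S\sinh\ell=\cosh(c/2)$, and hence
\[
R=S\cosh\ell,\qquad\sqrt\Delta=2SC\sinh^2\ell,\qquad|\dd d|=\frac{2S\cosh\ell}{C(1+\cosh\ell)}\,|\dd\log q_\eta|.
\]
By (F3), both sides of the identity equal
\[\frac{e^{d/2}(S\cosh\ell+C)}{2SC(1+\cosh\ell)}\,|\dd\log q_\eta|.\]

\smallskip\noindent\textsc{Remaining case.}
Now $\eta$ joins a mirror to a different boundary geodesic $\alpha$, and $\Sigma$ is not the annulus above. Let $\eta'$ be the arc from $\alpha$ to itself which surrounds $\eta$ and the mirror. It cuts off such an annulus containing $\eta$. The identity is already known for $\eta'$ on $X$, for $\eta$ on $X\|\eta'$, and for $\eta'$ on $X\|\eta$. Comparing the two orders of cutting along $\{\eta,\eta'\}$ gives it for $\eta$ on $X$.
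\end{proof}

\subsection{A bound for the boundary length}

\begin{lemma}\label{lem:spine}
There is a constant $K_0\geqslant1$, depending only on $\Sigma$, with the following property. If $X\in\M_\Sigma(\vec b)$, $T\geqslant0$, and $\log(1/q_\eta)\leqslant T$ for every arc $\eta$ on $X$, then
\[0\leqslant\Lambda(X)\leqslant|\vec b|+K_0(1+T).\]
\end{lemma}

\begin{proof}
There are no flippers, so $\Lambda$ is a length. Consider the spine of $X$, the set of points with at least two shortest paths to $\partial X$ (see \cite{BE}). It is a graph homotopy equivalent to $X$, with one infinite edge for each tine and with vertices of valence at least $3$. Its number of edges is thus bounded in terms of $\Sigma$. Each edge lifts into the bisector of two boundary geodesics of the universal cover, and projects to intervals of equal length on the two. These intervals cover $\partial X$ and have disjoint interiors.

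The intervals on the free boundary which face a cuff have total length at most $|\vec b|$. An interval which faces the adjacent arch across a tine has length at most $\log2$ outside the unit horocycle. An interval which faces a free boundary geodesic at distance $\ell_\eta>0$ lies in the projection of a geodesic at distance $\ell_\eta/2$. Its length is at most
\[2\log\coth(\ell_\eta/4)\leqslant2\log\bigl(1+2q_\eta^{-1/2}\bigr)\leqslant T+2\log3.\qedhere\]
\end{proof}

\section{Flippered volumes with an arbitrary coupling constant}\label{sec:coupling}

For $z>0$, define
\[W_\Sigma(z;\vec b;\vec q)=\int_{\M_\Sigma(\vec b;\vec q)}e^{-z\Lambda}\,\Omega .\]
Chekhov's coupling constant is $2z$. Without mirrors and up to normalization, $z=\frac12$ gives the volumes of \cite{HT26}, and $\vec q=\vec0$ gives weighted exponential volumes of \cite{GS26}. In this section, we
\begin{itemize}
\item compute $W_\Sigma$ (Proposition~\ref{prop:W}), and
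\item continue it analytically and bound it near $z=0$ (Lemma~\ref{lem:bound}).
\end{itemize}

\subsection{The $1$-crown}

By (F3), $W_{\AA_1}(z;d;q)$ is the even function $\varphi_q(d)=(R+C)^{1-2z}/(2R)$. For $|\mathrm{Re}\,v|<z$, put $f_q(v)=\int_\RR e^{vd}\varphi_q(d)\,\dd d$.

\begin{lemma}\label{lem:f}
(i) For $z>0$ and $q\geqslant0$,
\[f_q(v)=\frac{\Gamma(z+v)\Gamma(z-v)}{\Gamma(2z)}\;{}_2F_1(z+v,z-v;2z;-q).\]
For real $\xi$, we have $|f_q(i\xi)|\leqslant K_z\,e^{-3\pi|\xi|/4}f_q(0)$, with $K_z$ depending only on $z$.

(ii) The function $f_q(v)-\frac1{z-v}-\frac1{z+v}$ extends holomorphically to the region $|z|\leqslant\frac18$, $|q|\leqslant\frac18$, $|\mathrm{Re}\,v|\leqslant\frac12$. There, $f_q(v)=O(e^{-3\pi|\mathrm{Im}\,v|/4})$ uniformly for $|\mathrm{Im}\,v|\geqslant1$.
\end{lemma}

\begin{proof}
The identity $\sum_k\binom{2k+a}{k}t^k=(1-4t)^{-1/2}\bigl(\frac{2}{1+\sqrt{1-4t}}\bigr)^a$ gives, for $|q|<|C|^2$,
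\begin{equation}\label{eq:phi}
\varphi_q(d)=\sum_{k\geqslant0}\binom{2z+2k-1}{k}(-q)^k\,(2C)^{-2z-2k}.
\end{equation}
Since $\int_\RR e^{vd}(2C)^{-2a}\,\dd d=\Gamma(a+v)\Gamma(a-v)/\Gamma(2a)$, the formula in (i) holds for $q<1$. It extends to all $q\geqslant0$ by analyticity.

Next, $R^2=\cosh\frac{d+c}2\cosh\frac{d-c}2$. On the strip $|\mathrm{Im}\,d|\leqslant3\pi/4$, these two factors and $C$ have arguments in $[-3\pi/8,3\pi/8]$, and moduli comparable to their values at $\mathrm{Re}\,d$. Hence $|\varphi_q(d)|\leqslant K_z\varphi_q(\mathrm{Re}\,d)$. Shifting the contour to the edge of the strip gives the bound in (i).

In the region of (ii), \eqref{eq:phi} shows that $\varphi_q(d)-e^{-z|d|}=O(e^{-7|d|/8})$ for real $d$. This gives the holomorphic extension. The decay of $f_0$ follows from Stirling's formula. The decay of $f_q-f_0$ follows from the same contour shift, since \eqref{eq:phi} converges on the strip, where $|C|^2\geqslant\cos^2(3\pi/8)>\frac18$.
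\end{proof}

\subsection{General surfaces and the Jacobi transform}

To a mirror we attach the density $\beta(d)=e^{-zd}$. To a free boundary circle with $a\geqslant1$ punctures we attach $\beta(d)=d\cdot W_{\AA_a}(z;d;\vec q\,')$, where $\vec q\,'$ lists the straps on that circle.

\begin{proposition}\label{prop:W}
For $z>0$,
\begin{align}
W_{\AA_n}(z;d;\vec q)&=\frac1{2\pi i}\int_{i\RR}e^{-vd}\prod_{j=1}^nf_{q_j}(v)\,\dd v,\label{eq:crown}\\
W_{\DD_n}(z;\vec q)&=-\frac1{2\pi i}\int_{i\RR}Y'(v)\prod_{j=1}^nf_{q_j}(v)\,\dd v.\label{eq:disk}
\end{align}
For an annulus without cuffs, $W_\Sigma=\int_0^\infty\beta_1(d)\beta_2(d)\,\dd d/d$. For any other $\Sigma$, with $k$ mirrors,
\begin{equation}\label{eq:neck}
W_\Sigma=\frac1{k!}\int_{(0,\infty)^l}V_{h,m+l}(\vec b,\vec d)\prod_{j=1}^l\beta_j(d_j)\,\dd d_j .
\end{equation}
\end{proposition}

\begin{proof}
By (F4), $W_{\AA_n}$ is the convolution of the $\varphi_{q_j}$, which gives \eqref{eq:crown}. The last two formulae follow by applying (F1) to the geodesics which cut off the crowns. The twist along such a geodesic of length $d$ ranges over $\RR/d\mathbb Z$.

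For \eqref{eq:disk} we follow \cite[\S5.5]{HT26}, with the Jacobi transform in place of the Mehler--Fock transform. By Lemma~\ref{lem:f}(i), the Plancherel theorem for Jacobi functions with parameters $(2z-1,0)$ \cite[\S2]{Koo} says the following. The kernel $f_q(i\xi)$ defines mutually inverse unitary maps between
\[L^2\bigl((0,\infty),q^{2z-1}\dd q\bigr)\quad\text{and}\quad L^2\bigl((0,\infty),\pi^{-2}\xi\sinh(2\pi\xi)\,\dd\xi\bigr).\]
Cut $\AA_2$ into $\AA_1$ and $\DD_3$ by Proposition~\ref{prop:cut}, and take the Fourier transform in $d$. This gives
\begin{equation}\label{eq:product}
f_{q_1}(i\xi)f_{q_2}(i\xi)=2\int_0^\infty f_q(i\xi)\,W_{\DD_3}(z;q_1,q_2,q)\,q^{2z-1}\dd q .
\end{equation}
By (F3), $W_{\DD_3}$ is continuous in $q$ and is $O((1+q)^{-2z})$, so it lies in the first Hilbert space. Inverting \eqref{eq:product} proves \eqref{eq:disk} for $n=3$, because $Y'(i\xi)=-\xi\sinh(2\pi\xi)/2\pi$. Finally, Proposition~\ref{prop:cut} gives
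\[
W_{\DD_{n+1}}(z;\vec q)=2\int_0^\infty W_{\DD_n}(z;q_1,\dots,q_{n-1},q)\,W_{\DD_3}(z;q_n,q_{n+1},q)\,q^{2z-1}\dd q,
\]
and \eqref{eq:disk} follows by induction from \eqref{eq:product}. The bound in Lemma~\ref{lem:f}(i), together with \eqref{eq:product} at $\xi=0$, justifies exchanging the integrals.
\end{proof}

\subsection{Analytic continuation}

\begin{lemma}\label{lem:bound}
(i) $W_\Sigma$ extends holomorphically to $0<|z|\leqslant\frac18$, $|q_j|\leqslant\frac18$. If $|z|=1/N$ with $N\geqslant\max(8,|\vec b|)$, then $|W_\Sigma|\leqslant KN^D$.

(ii) For such $N$, we have $\int_{\M_\Sigma(\vec b)}\sum e^{-d/4}\,e^{-\Lambda/N}\,\Omega\leqslant KN^{D-1}$, where the sum runs over the lengths $d$ of the mirrors.
\end{lemma}

\begin{proof}
For small $z>0$, move the contours in \eqref{eq:crown} and \eqref{eq:disk} to $\mathrm{Re}\,v=\frac12$:
\begin{equation}\label{eq:shift}
\frac1{2\pi i}\int_{i\RR}=\int_\Gamma-\Res_{v=z}.
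\end{equation}
By Lemma~\ref{lem:f}(ii), the line integrals are holomorphic for $|z|,|q_j|\leqslant\frac18$. They are $O(e^{-d/2})$ for crowns and $O(1)$ for disks. For $\AA_n$, the residue is $e^{-zd}$ times a polynomial in $d$ and $1/z$ of total degree at most $n-1$, with bounded holomorphic coefficients. For $\DD_n$, compute the residue on the circle $|v-z|=|z|$. There $f_q=O(1/|z|)$ and $Y'=O(|z|^2)$, so the residue is $O(|z|^{3-n})$. This proves (i) for crowns and disks.

Insert the crown formula in \eqref{eq:neck} and use $\int_0^\infty d^ke^{-zd}\,\dd d=k!\,z^{-k-1}$. This gives the continuation. For the bound, count the degree in $(\vec b,\vec d,1/z)$. The polynomial $V_{h,m+l}$ has degree $6h-6+2m+2l$. A density $\beta$ with $a$ punctures adds at most $a$, and each of the $l$ integrations adds at most $1$. The total is $6h-6+2m+3l+n=D$. For the annulus, the same count gives $(n-1)+1=D$.

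In (ii), the integration against $e^{-d/4}$ does not raise the degree, so the total drops by one.
\end{proof}

\section{The volume of the thick part}\label{sec:thick}

We express the thick volume through the $W_\Sigma$ by inclusion--exclusion over short arcs. For short closed geodesics, this device appears in \cite{ABO,FV}. Here the individual terms have poles at $z=0$, so we estimate their sum on a small circle around that point.

Let $\mathcal S_k$ be the finite set of topological types of possibly disconnected surfaces $\Sigma'$ with $2k$ additional labelled punctures, such that gluing these in consecutive pairs gives $\Sigma$. The corresponding moduli spaces have dimension $D-k$. Put
\begin{equation}\label{eq:J}
J_\Sigma(z;\vec b;L)=\sum_{k=0}^D\frac1{k!}\Bigl(-\frac{e^{-2zL}}{2z}\Bigr)^k\sum_{\Sigma'\in\mathcal S_k}W_{\Sigma'}(z;\vec b;\vec0).
\end{equation}

\begin{theorem}\label{thm:finite}
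$J_\Sigma$ is holomorphic at $z=0$. Its value $P_\Sigma(\vec b;L)$ there is a polynomial in $L$, and
\[|\Vol^\varepsilon_\Sigma(\vec b)-P_\Sigma(\vec b;L)|\leqslant K\varepsilon\,(L+|\vec b|)^{D-1}.\]
\end{theorem}

\begin{proof}
Put $N=16K_0+L+|\vec b|$. Call an arc \emph{short} if it is shorter than $\varepsilon$. On the double of $X$ along its free boundary, short arcs give closed geodesics of length less than $1$. By the collar lemma \cite[Chapter~4]{Bus}, the short arcs are simple and disjoint, and there are at most $D$ of them. A mirror met by a short arc $\eta$ crosses its collar, so the length of that mirror satisfies
\begin{equation}\label{eq:collar}
d\geqslant2\log\coth(\ell_\eta/2)>\log(1/q_\eta)>L .
\end{equation}
Summing over all sets $\A$ of short arcs, define
\[
\Theta(X)=\sum_{\A}(-1)^{|\A|}\prod_{\text{mirrors met by }\A}\frac1{1-e^{-d}},\qquad I(z)=\int_{\M_\Sigma(\vec b)}\Theta\,e^{-z\Lambda}\,\Omega .
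\]

\smallskip\noindent\textsc{Step 1: $I(0)$ is close to the thick volume.}
Write $(1-e^{-d})^{-1}=1+(e^d-1)^{-1}$ and expand. Then $\Theta=\sum_B\Theta_B$, where $B$ runs over sets of mirrors and
\[
\Theta_B=\prod_{j\in B}\frac1{e^{d_j}-1}\sum_{\A\text{ meets every mirror in }B}(-1)^{|\A|}.
\]
The term $\Theta_\varnothing$ is the indicator function of the thick part.

Put $d_B=\sum_{j\in B}d_j$, and suppose $\Theta_B(X)\neq0$. Then every short arc meets a mirror in $B$, since otherwise adding or removing that arc would cancel the terms in pairs. By \eqref{eq:collar}, Lemma~\ref{lem:spine} applies with $T=L+d_B$, and gives $3\Lambda/N\leqslant3K_0+d_B/4$. Also $d_j>L$ for all $j\in B$. Hence, for $|z|\leqslant2/N$,
\[|\Theta_B\,e^{-z\Lambda}|\leqslant Ke^{-3d_B/4}\,e^{-\Lambda/N}.\]
It follows that $I$ is holomorphic for $|z|<2/N$. If $B\neq\varnothing$, then $e^{-d_B/2}\leqslant e^{-L/2}\leqslant\varepsilon$ on the support of $\Theta_B$. Lemma~\ref{lem:bound}(ii) now gives
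\begin{equation}\label{eq:step1}
|I(0)-\Vol^\varepsilon_\Sigma(\vec b)|\leqslant K\varepsilon N^{D-1}.
\end{equation}

\smallskip\noindent\textsc{Step 2: unfolding.}
By Nielsen cutting, a surface with an ordered list of $k$ disjoint oriented simple arcs is the same thing as a flippered surface of some type $\Sigma'\in\mathcal S_k$ whose paired straps have equal lengths. Each set of $k$ arcs has $2^kk!$ orderings and orientations. For real $z\in(0,2/N)$, Proposition~\ref{prop:cut} therefore gives
\[
I(z)=\sum_{k=0}^D\frac{(-1)^k}{k!}\sum_{\Sigma'\in\mathcal S_k}\int_{[0,e^{-L}]^k}W_{\Sigma'}(z;\vec b;\vec0,q_1,q_1,\dots,q_k,q_k)\prod_{i=1}^kq_i^{2z-1}\dd q_i .
\]
Expand $W_{\Sigma'}$ in powers of the $q_i$, and note that $e^{-L}<\frac1{15}$. The monomial $\prod q_i^{j_i}$ integrates to $\prod e^{-(2z+j_i)L}/(2z+j_i)$. By Lemma~\ref{lem:bound}(i), the resulting series converges locally uniformly for $0<|z|<2/N$, so it equals $I(z)$ there. The terms with all $j_i=0$ add up to $J_\Sigma$.

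On the circle $|z|=1/N$, the coefficient of $\prod q_i^{j_i}$ is at most $KN^{D-k}8^{\sum j_i}$, by Cauchy's estimate. An integral with $j_i=0$ is $O(N)$, while one with $j_i\geqslant1$ is $O(e^{-j_iL})$. Thus
\begin{equation}\label{eq:step2}
|I(z)-J_\Sigma(z;\vec b;L)|\leqslant Ke^{-L}N^{D-1}\qquad\text{for }|z|=1/N .
\end{equation}

\smallskip\noindent\textsc{Step 3: the poles cancel.}
By Lemma~\ref{lem:bound}(i), $J_\Sigma$ is meromorphic at $z=0$, and its Laurent coefficients are polynomials in $L$. Since $I$ is holomorphic, \eqref{eq:step2} shows that the coefficients of negative powers of $z$ tend to $0$ as $L\to\infty$. So they vanish identically. Averaging \eqref{eq:step2} over the circle and using \eqref{eq:step1} finishes the proof.
\end{proof}

Summing over $\Sigma$ proves Theorem~\ref{thm:fp}.

We next pass to generating series. Let $G_z(s)$ and $\F_z(s;L)$ be defined like $\F$ in \eqref{eq:gen}, with $P_\Sigma$ replaced by $W_\Sigma(z;\vec b;\vec0)$ and by $J_\Sigma$ respectively. A surface has weight $u^{-\chi}$, and gluing a pair of punctures lowers $\chi$ by $1$. The operator $\partial_s^{2k}$ selects and labels $2k$ punctures. So \eqref{eq:J}, applied to possibly disconnected surfaces, reads
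\begin{equation}\label{eq:heat}
\exp\F_z(s;L)=\exp\Bigl(-\frac{u\,e^{-2zL}}{2z}\,\partial_s^2\Bigr)\exp G_z(s).
\end{equation}
This is a finite identity in each degree for the grading $\deg u=2$, $\deg s=1$. It follows that $\exp\F_z(s;L)=\exp\bigl(u\frac{1-e^{-2zL}}{2z}\partial_s^2\bigr)\exp\F_z(s;0)$. Setting $z=0$ proves the second assertion of Theorem~\ref{thm:exact}.

\section{Renormalized volumes and open intersection numbers}\label{sec:open}

In this section, we
\begin{itemize}
\item write $\exp F^o$ as a formal Fourier transform (Lemma~\ref{lem:fourier}),
\item bring \eqref{eq:heat} into the same shape (Proposition~\ref{prop:integral}), and
\item compare the two expressions.
\end{itemize}

\subsection{Saddle point expansions and the KdV wave function}

Let $\Phi$ be real-analytic with $\Phi'(w_c)=0<\Phi''(w_c)$, and let $a$ be a formal series in $u$ with coefficients analytic near $w_c$. Write $\Phi_{\geqslant3}$ for $\Phi$ minus its quadratic Taylor polynomial at $w_c$, and put
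\[
\sint e^{\Phi/u}a\,\dd w=\frac{e^{\Phi(w_c)/u}}{\sqrt{\Phi''(w_c)}}\Bigl[\exp\Bigl(-\frac{u\,\partial_w^2}{2\Phi''(w_c)}\Bigr)\bigl(a\,e^{\Phi_{\geqslant3}/u}\bigr)\Bigr]_{w=w_c}.
\]
This is the asymptotic expansion of $\frac1{i\sqrt{2\pi u}}\int e^{\Phi/u}a\,\dd w$ along a short vertical segment through $w_c$. It therefore obeys the change of variables formula, with the absolute value of the Jacobian. It also vanishes on total derivatives and commutes with derivatives in parameters. Its logarithm is
\begin{equation}\label{eq:logsp}
\Phi(w_c)/u+\log\bigl(a(w_c)\,\Phi''(w_c)^{-1/2}\bigr)+O(u),
\end{equation}
where the coefficients of the remainder are polynomials in $1/\Phi''(w_c)$ and in derivatives of $\Phi$ and $\log a$ at $w_c$.

Put $[w]_a=t_a(e^{-wd})=(2a-1)!!\,w^{-2a-1}$ and
\[
\Psi(t;w)=w^{1/2}\exp\Bigl(\frac{w^3}{3u}-\frac1u\sum_{a\geqslant0}\frac{t_aw^{2a+1}}{(2a+1)!!}+F^c(t+u[w])\Bigr).
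\]
Up to a factor depending only on $w$ and $u$, the series $\psi=e^{-F^c(t)}\Psi$ is the wave function of \cite{Bur} with spectral parameter $-w/u$. Let
\[\mathsf L=\partial_{t_0}^2+2\,\frac{\partial^2F^c}{\partial t_0^2},\qquad \mathsf B_a=\frac{u^{2a}}{(2a+1)!!}(\mathsf L^{a+1/2})_+.\]
We quote three facts from \cite{Bur}. The first is a form of the Witten--Kontsevich theorem.
\begin{itemize}
\item[(B1)] (\S2.) $u^2\mathsf L\psi=w^2\psi$ and $\partial_{t_a}\psi=\mathsf B_a\psi$.
\item[(B2)] (Lemma~4.3.) At $t_1=t_2=\dots=0$, we have $\partial_{t_0}\psi=-\partial_w(\psi/w)$.
\item[(B3)] (\S1.2 and Theorem~3.1.) $\partial_{t_a}e^{F^o}=\mathsf B_ae^{F^o}$. At $t_1=t_2=\dots=0$, we have $uF^o=s_0^3/6+t_0s_0$.
\end{itemize}
We assign the \emph{weights}
\begin{equation}\label{eq:weights}
\operatorname{wt}u=3,\qquad\operatorname{wt}s=\operatorname{wt}s_0=\operatorname{wt}w=1,\qquad\operatorname{wt}t_a=2-2a .
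\end{equation}
By the dimension constraints, $F^c$ and $F^o$ have weight $0$.

The next lemma is known in various forms (see \cite{BY,DW,OS}). We include a proof to fix the normalization.

\begin{lemma}\label{lem:fourier}
For $s_0<0$, expanding at $w_c=-s_0$, we have the identity of formal series in $t$
\[\sint e^{s_0w^2/2u}\,\Psi(t;w)\,\dd w=\exp\bigl(F^o(t,s_0)+F^c(t)\bigr).\]
\end{lemma}

\begin{proof}
Let $Z=\sint e^{s_0w^2/2u}\psi\,\dd w$. By (B1) and (B3), $Z$ and $e^{F^o}$ satisfy the same evolution equations, so we may assume $t_1=t_2=\dots=0$. Then $\mathsf L=\partial_{t_0}^2+2t_0/u^2$. By (B2) and integration by parts, $u\,\partial_{t_0}Z=s_0Z$. By (B1),
\[u\,\partial_{s_0}Z=\tfrac12u^2\mathsf LZ=(s_0^2/2+t_0)Z.\]
Hence $Ze^{-F^o}$ is independent of $t_0$ and $s_0$. At $t_0=0$ it is, by homogeneity, a power series in $u/s_0^3$ with constant term $1$. So it equals $1$.
\end{proof}

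\subsection{Summing over tines}

\begin{proposition}\label{prop:integral}
Let $x=w^2/2$ in $Q$. For small $s<0$,
\begin{equation}\label{eq:integral}
\exp\bigl(\F(s;0)+F^c(t^*)\bigr)=\sint e^{sw^2/2u}\,\bigl[e^Q\Psi(t;w)\bigr]_{t=t^*}\,\dd w .
\end{equation}
The phase is $\Phi=Y(w)+s\,p(w)+H$, and its critical point is $w_c=-s+O(s^3)$. The identity means that the logarithms of both sides have the same coefficients in $u$ and the $\lambda_i$, as convergent series in $s$.
\end{proposition}

\begin{proof}
Define the even entire function
\[p_z(v)=-\frac z{f_0(v)}=\frac{(v^2-z^2)\,\Gamma(1+2z)}{2\,\Gamma(1+z+v)\,\Gamma(1+z-v)}.\]
It is holomorphic in $z$ near $0$, and satisfies $p_0=p$, $p_z(z)=0$ and $p_z'(z)=z$. Let $\rho_z$ and $H_z$ be given by \eqref{eq:rhoH} with $p_z$ in place of $p$. They are holomorphic in $(z,w)$ near $(0,0)$, and $\rho_z(d)=O(de^{-d/2})$ uniformly there.

\smallskip\noindent\textsc{Step 1: the series $G_z$.}
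Fix a small $z>0$. For $s'$ near $0$, put $y=-zs'$, and let $w$ be the solution of $p_z(w)=y$ near $z$. Then $s'f_0(v)=y/p_z(v)$. For $\phi$ holomorphic near $z$, Lagrange inversion gives
\begin{equation}\label{eq:lagrange}
\sum_{a\geqslant1}\frac{y^a}a\Res_{v=z}\frac{\phi'(v)}{p_z(v)^a}=\phi(w)-\phi(z).
\end{equation}
In $G_z(s')$, a free boundary circle with $a\geqslant1$ tines carries the factor $s'^a/a$, and a surface with $l$ such circles or mirrors carries $1/l!$. By \eqref{eq:crown}, \eqref{eq:shift} and \eqref{eq:lagrange} with $\phi(v)=e^{-vd}$, the total density of one circle is
\[
\beta(d)=e^{-zd}+\sum_{a\geqslant1}\frac{s'^a}a\,d\,W_{\AA_a}(z;d;\vec0)=e^{-wd}+\rho_z(d).
\]
For disks, use \eqref{eq:disk} and $\phi=Y$. The terms $a=1,2$ of \eqref{eq:lagrange} are then missing; call them $A_1y$ and $A_2y^2$. Proposition~\ref{prop:W} and \eqref{eq:closed} now give
\begin{equation}\label{eq:G}
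\begin{split}
G_z(s')={}&\frac1u\bigl(Y(w)-Y(z)-A_1y-A_2y^2+H_z\bigr)\\
&+\frac12\log\frac zw+\int_0^\infty\Bigl(e^{-wd}+\frac{\rho_z(d)}2\Bigr)\frac{\rho_z(d)}d\,\dd d\\
&+\int\frac{e^{-wb}-e^{-zb}+\rho_z(b)}b\,\dd\mu(b)\\
&+F^c\bigl(t^*+u\,t(\rho_z)+u[w]\bigr)-F^c(t^*).
\end{split}
\end{equation}
The four lines account for disks, annuli without cuffs, crowns, and all other surfaces. The second line is $\frac12\int_0^\infty(\beta(d)^2-e^{-2zd})\,\dd d/d$, evaluated with Frullani's integral.

To find $A_1$ and $A_2$, write $p_z(w)=\hat p(w^2/2)$, so that $\hat p'(z^2/2)=1$. Then
\[\frac{\dd Y}{\dd y}=\frac{\sin2\pi w}{2\pi\,\hat p'(w^2/2)},\qquad\frac{\dd w}{\dd y}=\frac1{w\,\hat p'(w^2/2)},\]
and so
\begin{equation}\label{eq:A}
A_1=\frac{\sin2\pi z}{2\pi},\qquad A_2=\frac{\cos2\pi z}{2z}-\frac{\sin2\pi z}{4\pi}\,\hat p''(z^2/2)=\frac1{2z}+O(z).
\end{equation}

\smallskip\noindent\textsc{Step 2: change of variables.}
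By Wick's formula, \eqref{eq:heat} at $L=0$ says that
\[\exp\F_z(s;0)=\sqrt z\sint\exp\Bigl(\frac{z(s'-s)^2}{2u}+G_z(s')\Bigr)\dd s',\]
where the logarithm of the right side is expanded in powers of $s$. Change the variable from $s'$ to $w$. Since $\frac12z(s'-s)^2=\frac{y^2}{2z}+sy+\frac12zs^2$, the phase becomes
\[
\Phi_z(w)=Y(w)+s\,p_z(w)+H_z+\Bigl[\frac{zs^2}2-Y(z)-A_1p_z(w)+\Bigl(\frac1{2z}-A_2\Bigr)p_z(w)^2\Bigr].
\]
By \eqref{eq:A}, the bracket is holomorphic at $z=0$ and vanishes there. Thus the disks cancel the pole of the Gaussian. The annuli cancel the remaining power of $z$:
\[\sqrt z\cdot\sqrt{z/w}\;|\dd s'|=w^{1/2}\,\frac{p_z'(w)}w\,\dd w .\]

\smallskip\noindent\textsc{Step 3: setting $z=0$.}
The function $\Phi_z'(w)/w$ is holomorphic in $(w,z,s)$ near the origin, with expansion $w+s-z+\dots$. So it has a unique small zero $w_c(z,s)$, which is holomorphic, and $\Phi_z''(w_c)/w_c$ is holomorphic and non-zero. This zero is the critical point used in Step 2, since that point is $w=z$ when $s=0$.

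By \eqref{eq:logsp} and \eqref{eq:G}, the coefficient of a monomial in $u$ and the $\lambda_i$ in the logarithm of the integral has the form $U(z,s)/w_c(z,s)^k$, with $U$ holomorphic near the origin. Let $\sum_nc_n(z)s^n$ be the same coefficient of $\F_z(s;0)$. By Step 2,
\[w_c(z,s)^k\sum_nc_n(z)s^n=U(z,s)\]
as power series in $s$, for small $z>0$. Each $c_n$ is holomorphic at $0$, by Theorem~\ref{thm:finite}. So this identity also holds at $z=0$, where $w_c(0,s)=-s+O(s^3)$ is not identically zero. Hence $\exp\F(s;0)$ is obtained by putting $z=0$ in the integrand of Step 2.

It remains to recognise that integrand. We have
\[\frac{w^3}3-\sum_a\frac{\gamma_aw^{2a+1}}{(2a+1)!!}=Y(w),\qquad\sum_a\frac{t_a(\nu)\,w^{2a+1}}{(2a+1)!!}=\int\frac{\sinh wb}b\,\dd\nu(b).\]
In the second and third lines of \eqref{eq:G}, write $e^{-wd}=\cosh wd-\sinh wd$, and likewise for $e^{-wb}$. The $\sinh$ terms, $Y(w)/u$, the factor $w^{1/2}$ and the fourth line combine to $e^{-F^c(t^*)}\Psi(t^*+u\,t(\rho);w)$. The remaining terms are $sx/u$ and the first three terms of \eqref{eq:Q}. This proves \eqref{eq:integral}.
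\end{proof}

\subsection{The exact formula}\label{sec:exact}

\begin{proof}[Proof of Theorem~\ref{thm:exact}]
Put $\widetilde Q=Q+\sum_at_a^*\partial_{t_a}$. Applying $e^Q$ and setting $t=t^*$ is the same as applying $e^{\widetilde Q}$ and setting $t=0$. For the weights \eqref{eq:weights}, $x=u\partial_{s_0}$ has weight $2$. Since $p(w)-x=O(x^2)$ and $H=O(x^3)$, every term of $\widetilde Q$ has positive weight, and there are finitely many terms of each weight. Therefore, for a parameter $\theta$, the series
\begin{equation}\label{eq:theta1}
\log\Bigl(e^{\theta\widetilde Q}\exp(F^o+F^c)\Big|_{t=0,\ s_0=s}\Bigr)
\end{equation}
is well defined, and its coefficients in $u$, $s$ and the $\lambda_i$ are polynomials in $\theta$. We compare it with
\begin{equation}\label{eq:theta2}
\log\sint e^{sw^2/2u}\bigl[e^{\theta\widetilde Q}\Psi(t;w)\bigr]_{t=0}\,\dd w,\qquad x=w^2/2 .
\end{equation}
The phase in \eqref{eq:theta2} is $(1-\theta)(w^3/3+sw^2/2)+\theta\Phi$. Its critical point $-s+O(s^3)$ is holomorphic for $|\theta|<2$ and small $s$. By \eqref{eq:logsp}, the coefficients of \eqref{eq:theta2} in $u$ and the $\lambda_i$ are Laurent series in $s$, with coefficients holomorphic for $|\theta|<2$.

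The Taylor coefficients at $\theta=0$ of the integral in \eqref{eq:theta2} are found by differentiating under the integral sign. Multiplication of $e^{s_0w^2/2u}$ by $w^2/2$ is the action of $u\partial_{s_0}$. The expansions of $\widetilde Q^j\Psi$ converge near $w=-s$ at each order in $u$, so we may apply Lemma~\ref{lem:fourier} term by term. It shows that \eqref{eq:theta1} and \eqref{eq:theta2} have the same Taylor series in $\theta$. They therefore agree at $\theta=1$, and Proposition~\ref{prop:integral} completes the proof.
\end{proof}

\subsection{Leading coefficients}\label{sec:leading}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Write $\rho(b)/b=\sum_{k\geqslant1}r_k(b)x^k$. Each $r_k(b)$ is $O(e^{-b/2})$, and in particular is bounded on $(0,\infty)$. By Theorem~\ref{thm:exact}, $P_{g,n,m}$ is a polynomial in $L$, the $b_i$ and the $r_k(b_i)$.

Extend \eqref{eq:weights} by giving $b_i$, $\lambda_i$ and $L$ weight $-1$, and treat the $r_k(b_i)$ as independent constants of weight $0$. The operator $uL\partial_s^2$ has weight $0$. All terms of $\widetilde Q$ have non-negative weight, and its part of weight zero is
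\[
\sum_i\lambda_i\Bigl(u\sum_{a\geqslant0}\frac{b_i^{2a}}{(2a)!!}\,\partial_{t_a}+\sum_{k\geqslant0}\frac{b_i^{2k+1}(2x)^{k+1}}{(2k+2)!}\Bigr).
\]
By \eqref{eq:ext}, $x^{k+1}$ acts on $\exp F^{o,\mathrm{ext}}$ as $u\,(k+1)!\,\partial_{t_{k+1/2}}$. So this operator acts as
\[u\sum_i\lambda_i\sum_{\alpha\geqslant0}\frac{b_i^\alpha}{\alpha!!}\,\partial_{t_{\alpha/2}}.\]
Take logarithms in Theorem~\ref{thm:exact}. We find that $\F(s;L)$ has no terms of negative weight. The closed contributions of weight zero on the two sides cancel, and the weight zero part of $\F(s;0)$ is
\[F^{o,\mathrm{ext}}\quad\text{evaluated at}\quad t_{\alpha/2}=s\,\delta_{\alpha,1}+u\sum_i\lambda_i\frac{b_i^\alpha}{\alpha!!}.\]

The monomial $u^{g-1+m}s^n\lambda_1\cdots\lambda_m\,L^j\prod b_i^{\alpha_i}$ has weight $D-j-\sum\alpha_i$. Hence only monomials with $j+\sum\alpha_i\leqslant D$ occur in $P_{g,n,m}$. Those with $\sum\alpha_i=D$ form the polynomial of Theorem~\ref{thm:main}. Each of the others is at most $KL(L+|\vec b|)^{D-1}$, and the error in Theorem~\ref{thm:fp} obeys the same bound.
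\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:polylog}]
Each $r_k(b)$ is a finite linear combination of integrals $\int_\Gamma e^{-vb}p(v)^{-a}\,\dd v$ with $a\geqslant1$. Move the contour to the right. The residue at an integer $j\geqslant1$ is $(-1)^{aj}e^{-jb}j^{-a}$ times a fixed polynomial in $b$ and $1/j$. Summing over $j$ gives the claim.
\end{proof}

\section{Closed formulae}\label{sec:examples}

Summing residues as above gives $r_1(b)=2\log(1+e^{-b})$, and
\[
\vartheta(b)=2\log(2\cosh\tfrac b2)\,x+O(x^2),\quad E=-\tfrac{\pi^2}2x+O(x^2),\quad H=4\zeta(3)x^3+O(x^4).
\]

\subsection{Polygons and crowns}
The phase $\Phi$ has critical point $w_c=-s-\frac{\pi^2}3s^3+O(s^4)$. By \eqref{eq:integral} and \eqref{eq:logsp},
\begin{align*}
\sum_nV^{\mathrm{ren}}_{0,n,0}\frac{s^n}{n!}&=\Phi(w_c)=\frac{s^3}6+\frac{\pi^2s^5}{20}+\frac{\zeta(3)s^6}2+O(s^7),\\
\sum_nV^{\mathrm{ren}}_{0,n,1}(b)\frac{s^n}{n!}&=\Bigl[\vartheta(b)-\frac{\sinh wb}b\Bigr]_{w=w_c}=s+\log(2\cosh\tfrac b2)\,s^2+\frac{b^2+2\pi^2}6s^3+O(s^4).
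\end{align*}
The leading term of $V^{\mathrm{ren}}_{0,3,1}$ recovers $\langle\tau_1\sigma^3\rangle^o_0=2$.

\subsection{Pairs of pants with mirrors}
We have $\langle\tau_0\sigma\rangle^o_0=1$ and $\langle\tau_1\rangle^o_1=\langle\tau_0\tau_2\rangle^o_1=\frac12$. Theorem~\ref{thm:exact} gives
\begin{align*}
P_{0,0,2}(b_1,b_2;L)&=2L+2\log\bigl(4\cosh\tfrac{b_1}2\cosh\tfrac{b_2}2\bigr),\\
V^{\mathrm{ren}}_{1,0,1}(b)&=\frac{b^2}2\langle\tau_1\rangle^o_1+2\pi^2\langle\tau_0\tau_2\rangle^o_1-\frac{\pi^2}2\langle\tau_0\sigma\rangle^o_0=\frac{b^2+2\pi^2}4 .
\end{align*}
The first formula is easily checked by hand. The space $\M_{0,0,2}(\vec b)$ is parametrised by the length of the mirror, and its surfaces have a single simple arc. By the proof of Proposition~\ref{prop:cut},
\[\Vol^\varepsilon_{0,0,2}(\vec b)=\sum_{i=1,2}2\operatorname{arcsinh}\bigl(e^{L/2}\cosh\tfrac{b_i}2\bigr)=P_{0,0,2}(\vec b;L)+O(\varepsilon^2).\]

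\end{document}
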